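\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[a4paper,textwidth=158mm,textheight=238mm,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Hh}{\mathbb H}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\artanh}{artanh}

\title[Carath\'eodory distances and quasiconformal extension]
{Carath\'eodory distances on Teichm\"uller spaces and sharp quasiconformal extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

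\begin{document}

\begin{abstract}
We prove that the Carath\'eodory and Teichm\"uller distances on the Teichm\"uller space of a surface of finite type are bi-Lipschitz equivalent, with a constant independent of the surface. The proof rests on an extension theorem. If a homeomorphism of the circle distorts moduli of quadrilaterals by a factor at most $M$ and is compatible with a torsion-free cofinite Fuchsian group, then it has an equivariant quasiconformal extension of dilatation $O(M^2)$. Without a group, we show that it has an extension of dilatation $O(M\log M)$, whereas the Beurling--Ahlfors theorem gives a bound exponential in $M$. Both orders of growth are optimal.
\end{abstract}
\maketitle

\section{Introduction}

In 1971, Royden~\cite{Roy71} identified the Teichm\"uller distance $d$ with the Kobayashi distance of Teichm\"uller space. It has been a basic problem since then to decide how much of $d$ is detected by bounded holomorphic functions, that is, to compare $d$ with the \emph{Carath\'eodory distance}
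\[
c(X,Y)=\sup\{\artanh|F(Y)|:\ F\text{ holomorphic},\ |F|<1,\ F(X)=0\}.
\]
One always has $c\le d$. Earle~\cite{Ear74} proved that $c$ is complete, and Kra~\cite{Kra81} that $c=d$ on abelian Teichm\"uller disks. Markovic~\cite{Mar18} showed that $c\ne d$ for closed surfaces of genus at least two; see also~\cite{GM20}.

The two \emph{infinitesimal} metrics are known to be equivalent; see Liu--Sun--Yau~\cite{LSY04} and Yeung~\cite{Yeu05}. However, a Carath\'eodory distance is in general smaller than the integral of its infinitesimal metric, so this says nothing about distant points. For such points the classical extension theorems give $c\ge\frac12\log d-O(1)$, and we know of no better general bound in the literature. We show that the growth is linear. Let $\T_{g,n}$ be the Teichm\"uller space of surfaces of genus $g$ with $n$ punctures, where $2g-2+n>0$.

\begin{mainthm}\label{thm:car}
There is an absolute constant $C$ such that, on every $\T_{g,n}$,
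\[
\tfrac12\,d-C\le c\le d\qquad\text{and}\qquad d\le C\,c .
\]
\end{mainthm}

\begin{remark}
The two distances are not asymptotically equal. For each $g\ge2$ there is a pseudo-Anosov orbit in $\T_{g,0}$ along which $c/d$ tends to a limit in $[\frac12,1)$; see Proposition~\ref{prop:gap}. We do not know whether the coefficient $\frac12$ is optimal.
\end{remark}

Theorem~\ref{thm:car} is deduced from a quantitative solution of the boundary correspondence problem of Beurling and Ahlfors~\cite{BA56}. Let $h$ be a quasisymmetric homeomorphism of the boundary of the upper half-plane $\Hh$. Write $M(h)$ for the supremum of the factors by which $h$ multiplies the moduli of quadrilaterals with domain $\Hh$, and $K(h)$ for the least dilatation of a quasiconformal extension of $h$. If $h$ conjugates a Fuchsian group $\Gamma$ to a Fuchsian group, we call it \emph{$\Gamma$-compatible} and write $K_\Gamma(h)$ for the least dilatation of an equivariant extension. Then
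\[
M(h)\le K(h)\le K_\Gamma(h).
\]

\begin{mainthm}\label{thm:equiv}
There is an absolute constant $C$ such that
\[
K_\Gamma(h)\le C\,M(h)^2
\]
for every torsion-free cofinite Fuchsian group $\Gamma$ and every $\Gamma$-compatible $h$. The order $M^2$ is optimal.
\end{mainthm}

The comparison of $M(h)$ with $K(h)$ has its own history. It was conjectured that the two are equal, until Anderson and Hinkkanen~\cite{AH95} found a counterexample. The cases of equality were then studied in~\cite{Wu97,Str99}. In the converse direction, the Beurling--Ahlfors extension, with Lehtinen's estimate~\cite{Leh83}, gives $K(h)=O(e^{\pi M(h)})$. We determine the true order of growth.

\begin{mainthm}\label{thm:univ}
There is an absolute constant $C$ such that every quasisymmetric $h$ satisfies
\[
K(h)\le C\,M(h)\log\bigl(2M(h)\bigr).
\]
The order $M\log M$ is optimal. In particular, $K(h)/M(h)$ is unbounded.
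\end{mainthm}

Here are two consequences for the universal Teichm\"uller space $\T$. Let $\kappa(h)$ be the Grunsky norm of the point $[h]\in\T$; it is the reciprocal of the first Fredholm eigenvalue of the associated quasicircle.

\begin{corollary}\label{cor:main}
The following hold with an absolute constant $C$.
\begin{enumerate}
\item If $c$ and $d$ are the distances in $\T$ from $[\mathrm{id}]$ to $[h]$, then
\[
d-\tfrac12\log(1+d)-C\le\artanh\kappa(h)\le c\le d .
\]
\item For $\Gamma$ torsion-free and cofinite, the inclusion $\T(\Gamma)\subset\T$ satisfies
\[
d_{\T}\le d_{\T(\Gamma)}\le2d_{\T}+C .
\]
The factor $2$ is optimal for every cocompact $\Gamma$.
\end{enumerate}
\end{corollary}

Krushkal~\cite{Kru04} has asserted that $c=d$ on $\T$. We do not use this assertion, and it would not give the first inequality in (1). In (2), the comparison with factor $3$ appears in \cite[Chapter~V]{Leh87}, and McMullen~\cite{McM89} proved that the inclusion is a strict contraction.

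\subsection*{Methods}
We do not construct extensions. We start from the extremal Teichm\"uller map and bound its dilatation, which is the ratio of the areas of two quadratic differentials. The horizontal trajectories of the two differentials have endpoints that correspond under $h$. Up to absolute constants, the area can be recovered from these endpoints as a sum of squares of local masses of trajectories. Sums of this kind, taken over pants decompositions, appear in the work of Minsky~\cite{Min96} and \v Sari\'c~\cite{Sar24}. We work in the universal cover, where neither the topology nor the thin part is visible. A Schur test then gives Theorem~\ref{thm:equiv}. The closest earlier result is the comparison of Choi and Rafi~\cite{CR07} between the Teichm\"uller and Lipschitz metrics. It holds in the thick part with constants depending on the surface, and it fails in the thin part.

Without a group we may fix a point at infinity and use dyadic intervals. The local masses in the target are then bounded by sums along chains in the dyadic tree of the source, and the quadrilateral condition limits how many chains can share a long segment. The logarithm in Theorem~\ref{thm:univ} comes from an inequality for such families of chains. For chains with a common top, this inequality is a discrete form of the one-box condition for Carleson measures of the Dirichlet space~\cite{EKMR15}. The point here is to allow arbitrary tops without losing a second logarithm. The iterates of a single pseudo-Anosov map show that both extension theorems are sharp.

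\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects the classical facts that we use. The inequality of Theorem~\ref{thm:equiv} is proved in Section~\ref{sec:energy}, and Theorem~\ref{thm:car} in Section~\ref{sec:car}. Sections~\ref{sec:chains} and~\ref{sec:univ} give the inequality of Theorem~\ref{thm:univ}. Section~\ref{sec:sharp} contains the examples and the proof of Corollary~\ref{cor:main}.

\section{Notation and preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Outside Section~\ref{sec:sharp}, all implied constants are absolute. The half-plane carries the metric of curvature $-1$, with distance $d_\Hh$, arc length $ds$ and area $dA$.

\subsection{Quadrilaterals}
A \emph{quadrilateral} is a positively ordered quadruple $Q=(q_0,q_1,q_2,q_3)$ in $\partial\Hh$. Its \emph{sides} are the four closed arcs of $\partial\Hh$ between consecutive vertices. Its modulus $\Lambda(Q)$ is the extremal distance in $\Hh$ between $[q_0,q_1]$ and $[q_2,q_3]$. Thus
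\[
M(h)=\sup_Q\Lambda(hQ)/\Lambda(Q).
\]
A M\"obius map takes $Q$ to $(-1,0,t,\infty)$ for a unique $t=t(Q)>0$. For example, $t(x_0,x_1,x_2,\infty)=(x_2-x_1)/(x_1-x_0)$. The modulus is an increasing function of $t$, and \cite[Chapter~III]{Ahl66}
\begin{equation}\label{eq:mod}
\Lambda(t)\Lambda(1/t)=1,\qquad \Lambda(t)\asymp1+\log t\quad(t\ge1).
\end{equation}
A cyclic shift of the vertices replaces $t$ by $1/t$. Hence $M(h^{-1})=M(h)$, and
\begin{equation}\label{eq:square}
t(Q)=1\quad\Longrightarrow\quad|\log t(h^{\pm1}Q)|\lesssim M(h).
\end{equation}

\subsection{Bounded holomorphic functions}
The space $\T$ consists of the quasisymmetric maps modulo postcomposition by M\"obius maps, and $\T(\Gamma)$ is the complex submanifold of $\Gamma$-compatible classes. The Teichm\"uller distances from $[\mathrm{id}]$ to $[h]$ in these spaces are $\frac12\log K(h)$ and $\frac12\log K_\Gamma(h)$. A change of base point is a biholomorphic isometry. So any two points of $\T_{g,n}$ may be written as $[\mathrm{id}],[h]\in\T(\Gamma)$, where $\Gamma$ uniformizes the first point. The next lemma is classical; compare Shiga~\cite{Shi84}.

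\begin{lemma}\label{lem:grunsky}
Let $c$ and $d$ be the distances from $[\mathrm{id}]$ to $[h]$ in $\T$ or in $\T(\Gamma)$. Then
\[
c\ge\artanh\kappa(h)\ge\tfrac12\log M(h),\qquad \tanh c\ge\tfrac13\tanh d .
\]
\end{lemma}

\begin{proof}
In Bers' model, $[h]$ corresponds to a univalent function $w(z)=z+O(1/z)$ on $|z|>1$ such that the curve $w(\partial\D)$ has conformal welding $h$. Write
\[
\log\frac{w(z)-w(\zeta)}{z-\zeta}=-\sum_{j,k\ge1}b_{jk}z^{-j}\zeta^{-k}.
\]
For a finitely supported unit vector $(x_j)\in\ell^2$, the sum $\sum\sqrt{jk}\,b_{jk}x_jx_k$ is a holomorphic function on $\T$. It vanishes at $[\mathrm{id}]$, and it has modulus less than one by Grunsky's inequality. The supremum of these moduli at $[h]$ is by definition $\kappa=\kappa(h)$. Thus $c\ge\artanh\kappa$.

By the theorem of K\"uhnau and Schiffer~\cite{Kuh82,Sch81},
\[
\kappa=\sup_u\frac{|D_+(u)-D_-(u)|}{D_+(u)+D_-(u)}.
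\]
Here $u$ runs over the nonconstant real continuous functions on the sphere that are harmonic off $w(\partial\D)$ and have finite Dirichlet integrals $D_\pm(u)$ on its two sides. So composing continuous boundary values with $h$ multiplies the Dirichlet integral of the harmonic extension by at most $(1+\kappa)/(1-\kappa)$. Apply this to the extremal potential of $hQ$. It is continuous up to the boundary, equals $0$ and $1$ on two opposite sides, and has Dirichlet integral $1/\Lambda(hQ)$. Dirichlet's principle gives $\Lambda(hQ)/\Lambda(Q)\le(1+\kappa)/(1-\kappa)$, which is the second inequality.

Finally, let $s=\sup(|z|^2-1)^2|Sw(z)|$ be the norm of the Schwarzian derivative. The Bers embedding lies in the ball of radius $6$, so $\tanh c\ge s/6$. The Ahlfors--Weill extension is equivariant and gives $\tanh d\le s/2$ when $s<2$; see~\cite{Leh87}. For $s\ge2$ this last inequality is trivial.
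\end{proof}

\subsection{Trajectories}\label{sub:traj}
For a holomorphic quadratic differential $\varphi$, let $\|\varphi\|=\int|\varphi|$, and let $\len_\varphi$ denote length in the metric $|\varphi|^{1/2}$. In a natural coordinate $x+iy$, the horizontal trajectories carry the transverse measure $d\mu_\varphi=|dy|$. A \emph{Teichm\"uller map} of dilatation $K$ has the form $x+iy\mapsto Kx+iy$ in natural coordinates of integrable differentials $\varphi$ and $\psi$. It sends $\mu_\varphi$ to $\mu_\psi$, and we normalize it by
\begin{equation}\label{eq:norm}
\|\varphi\|=1,\qquad\|\psi\|=K .
\end{equation}

Suppose first that $\Gamma$ is torsion-free and cofinite. By Teichm\"uller's theorem, the extremal equivariant extension of a $\Gamma$-compatible map is M\"obius or is the lift of a Teichm\"uller map. We use the standard correspondence between measured foliations and measured laminations~\cite{Lev83,GM91}, in the following form.

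\begin{enumerate}
\item[(F)] Let $\varphi\ne0$ be integrable on $\Hh/\Gamma$. Almost every lifted horizontal trajectory $\alpha$ converges to two distinct points of $\partial\Hh$. Let $\alpha^*$ be the geodesic joining them. The image $\mu^*_\varphi$ of $\mu_\varphi$ under $\alpha\mapsto\alpha^*$ is a $\Gamma$-invariant measured geodesic lamination, and the intersection number $i(\mu^*_\varphi,\mu^*_{-\varphi})$ equals $\|\varphi\|$.
\end{enumerate}

In $\T$, the Strebel points are dense by a theorem of Lakic~\cite{Lak97}, and at a Strebel point the extremal extension is a Teichm\"uller map; see also~\cite{GL00}. For $\varphi\ne0$ integrable on $\Hh$ we use the following facts \cite[\S\S16, 19]{Str84}.

\begin{enumerate}
\item[(U1)] Almost every horizontal trajectory $\alpha$ is a cross-cut with two distinct endpoints in $\partial\Hh$, and $\|\varphi\|=\int\len_\varphi(\alpha)\,d\mu_\varphi(\alpha)$.
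\item[(U2)] The trajectories that meet a curve $\sigma$ have $\mu_\varphi$-measure at most $\len_\varphi(\sigma)$.
\item[(U3)] A compact arc of a trajectory minimizes $\len_\varphi$ between its endpoints.
\end{enumerate}
By the length--area inequality, each point of $\partial\Hh$ is cut off by arbitrarily small circular arcs of arbitrarily small $\varphi$-length. Hence (U3) extends to whole cross-cuts. By (U2), it also follows that the trajectories ending at $\infty$ have measure zero.

\section{Energy of laminations and Theorem~\ref{thm:equiv}}\label{sec:energy}

Let $\Gamma$ be torsion-free and cofinite, and let $\mu$ be a $\Gamma$-invariant measure on the set of geodesics of $\Hh$. Define its \emph{local mass} and its \emph{energy} by
\[
m_\mu(z)=\mu\{\beta:d_\Hh(z,\beta)\le1\},\qquad
E(\mu)=\int_{\Hh/\Gamma}m_\mu^2\,dA .
\]
We shall often \emph{unfold} integrals, as follows. Suppose that $\Gamma$ acts freely and properly on two spaces $Z$ and $Z'$, preserving measures, and that $F\ge0$ is invariant under the diagonal action. Then
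\[
\int_{Z/\Gamma}\int_{Z'}F=\int_{Z'/\Gamma}\int_ZF,
\]
since both sides equal the integral of $F$ over $(Z\times Z')/\Gamma$.

\subsection{Energy and area}
The first two lemmas compare $E(\mu_\varphi^*)$ with $\|\varphi\|$.

\begin{lemma}\label{lem:upper}
If $\varphi\ne0$ is integrable on $\Hh/\Gamma$, then $E(\mu^*_\varphi)\lesssim\|\varphi\|$.
\end{lemma}

\begin{proof}
Lift $\varphi$ to $\Hh$ and write $|\varphi|=\rho^2dA$. Integration along trajectories gives $ds\,d\mu_\varphi=\rho\,dA$. For almost every $\zeta\in\Hh$, let $\alpha$ be the trajectory through $\zeta$, and let $p(\zeta)$ be the point of $\alpha^*$ nearest to $\zeta$. The map $p$ is equivariant.

Suppose that $d_\Hh(z,\alpha^*)\le1$. Then $\alpha^*$ contains a segment of length $2$ within distance $2$ of $z$. Since $\alpha$ and $\alpha^*$ have the same endpoints, $p(\alpha)$ covers this segment. At $\zeta$, the differential of the projection to $\alpha^*$ has norm $1/\cosh d_\Hh(\zeta,p(\zeta))$. This is $\lesssim e^{-d_\Hh(z,\zeta)}$ when $d_\Hh(z,p(\zeta))\le2$. Let $\chi(z,\zeta)$ be the indicator function of the latter condition. We have shown that
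\[
1\lesssim\int_\alpha\chi(z,\zeta)\,e^{-d_\Hh(z,\zeta)}\,ds(\zeta).
\]
Integrating over these $\alpha$ gives
\[
m_{\mu_\varphi^*}(z)\lesssim\int_\Hh\chi(z,\zeta)\,e^{-d_\Hh(z,\zeta)}\rho(\zeta)\,dA(\zeta).
\]
The function $e^{-2d_\Hh(z,\cdot)}$ is integrable on $\Hh$, so the Cauchy--Schwarz inequality yields
\[
m_{\mu_\varphi^*}(z)^2\lesssim\int_\Hh\chi(z,\zeta)\rho(\zeta)^2\,dA(\zeta).
\]
Integrate over $z\in\Hh/\Gamma$ and unfold. For fixed $\zeta$, the integral of $\chi(\cdot,\zeta)$ is the area of a disk of radius $2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:lower}
If $\varphi\ne0$ is integrable on $\Hh/\Gamma$, then $\|\varphi\|\lesssim E(\mu^*_\varphi)$.
\end{lemma}

\begin{proof}
Put $\mu=\mu^*_\varphi$ and $\nu=\mu^*_{-\varphi}$. Restrict $\mu\times\nu$ to the pairs of crossing geodesics, and push it forward to the crossing point. This gives an invariant measure on $\Hh$ whose mass on $\Hh/\Gamma$ is $i(\mu,\nu)=\|\varphi\|$. The unit disk about $z$ has mass at most $m_\mu(z)m_\nu(z)$. By unfolding and Lemma~\ref{lem:upper},
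\[
\|\varphi\|\lesssim\int_{\Hh/\Gamma}m_\mu m_\nu\,dA\le E(\mu)^{1/2}E(\nu)^{1/2}
\lesssim E(\mu)^{1/2}\|\varphi\|^{1/2}.\qedhere
\]
\end{proof}

\subsection{The spine of a quadrilateral}
Normalize a quadrilateral as $Q=(-r,0,s,\infty)$, with $r,s>0$. Its \emph{spine} $\sigma(Q)$ is the geodesic segment from $ir$ to $is$, which has length $|\log t(Q)|$. Let $B(Q)$ be the set of geodesics that join two opposite sides of $Q$.

\begin{lemma}\label{lem:spine}
Every geodesic in $B(Q)$ passes within distance $1$ of $\sigma(Q)$. There is an absolute $\theta>0$ such that, seen from any point within distance $2$ of $\sigma(Q)$, some two opposite sides of $Q$ both have visual angle at least $\theta$.
\end{lemma}

\begin{proof}
The point $is$ has distance $\operatorname{arsinh}1<1$ from each of the geodesics $(0,s)$ and $(s,\infty)$. The same holds for $ir$ and the geodesics $(-r,0)$ and $(\infty,-r)$. Hence any two opposite edges of the ideal polygon spanned by $Q$ are joined by a path within distance $1$ of $\sigma(Q)$. A geodesic in $B(Q)$ separates two opposite edges or equals one of them, so it meets such a path.

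Let $iu\in\sigma(Q)$. If $r\le u\le s$, the sides $[0,s]$ and $[-\infty,-r]$ have visual angle at least $\pi/2$ from $iu$. If $s\le u\le r$, the other two sides do. Moving the point by a distance at most $2$ changes visual angles by a factor at most $e^2$.
\end{proof}

\subsection{Distortion of energy}

\begin{proposition}\label{prop:schur}
Let $h$ be $\Gamma$-compatible and put $\Gamma'=h\Gamma h^{-1}$. Then $E(h_*\mu)\lesssim M(h)^2E(\mu)$, where the left side is computed on $\Hh/\Gamma'$.
\end{proposition}

\begin{proof}
Put $M=M(h)$. Give $G=\mathrm{PSL}_2(\R)$ the Haar measure that projects to $dA$ under $g\mapsto g(i)$. Let $Q_0=(-1,0,1,\infty)$, whose spine is the point $i$. Let $N_g$ be the closed $2$-neighborhood of $\sigma(h^{-1}gQ_0)$. We claim that
\begin{equation}\label{eq:rows}
\operatorname{area}(N_g)\lesssim M\quad(g\in G),\qquad
\operatorname{vol}\{g:z\in N_g\}\lesssim M\quad(z\in\Hh).
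\end{equation}

The first bound follows from \eqref{eq:square}. For the second, divide $\partial\Hh$ into a bounded number of arcs of equal visual angle, at most $\theta/4$, as seen from $z$. If $z\in N_g$, then by Lemma~\ref{lem:spine} two opposite sides of $h^{-1}gQ_0$ contain nonadjacent arcs $A,A'$ of this division. There are boundedly many pairs $A,A'$, and we fix one. The extremal distance between $A$ and $A'$ is bounded, so that between $h(A)$ and $h(A')$ is $\lesssim M$. Choose a M\"obius coordinate $\zeta$ in the target for which
\[
h(A)=[-1,1],\qquad h(A')=\{x\in\R:|x|\ge R\}\cup\{\infty\}.
\]
The extremal distance between these arcs is at least $(\log R)/\pi$, so $\log R\lesssim M$. The geodesics $(1,R)$ and $(-R,-1)$ belong to $B(gQ_0)$, so both pass within distance $1$ of the point $g(i)$. In the coordinate $\zeta$, this point therefore lies within distance $1$ of the imaginary axis and satisfies $e^{-1}\le|\zeta|\le eR$. That region has area $\lesssim1+\log R$, which proves \eqref{eq:rows}.

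Put $b(g)=h_*\mu(B(gQ_0))=\mu(B(h^{-1}gQ_0))$. Some geodesic through $i$ is an interior point of $B(Q_0)$. By homogeneity, whenever $d_\Hh(z,\beta)\le1$, the set of $g$ with $\beta\in B(gQ_0)$ and $d_\Hh(g(i),z)\le2$ has measure $\gtrsim1$. Thus
\[
m_{h_*\mu}(z)\lesssim\int_{d_\Hh(g(i),z)\le2}b(g)\,dg .
\]
The Cauchy--Schwarz inequality and unfolding give $E(h_*\mu)\lesssim\int_{\Gamma'\backslash G}b^2\,dg$.

By Lemma~\ref{lem:spine}, each geodesic in $B(h^{-1}gQ_0)$ passes through the center of a unit disk contained in $N_g$. Hence $b(g)\lesssim\int_{N_g}m_\mu\,dA$, and the first bound in \eqref{eq:rows} gives
\[
b(g)^2\lesssim M\int_{N_g}m_\mu^2\,dA .
\]
Note that $N_{h\gamma h^{-1}g}=\gamma N_g$ for $\gamma\in\Gamma$. We may therefore integrate over $\Gamma'\backslash G$ and unfold. The second bound in \eqref{eq:rows} completes the proof.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:equiv}]
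We may assume that $K=K_\Gamma(h)>1$. Let $\varphi,\psi$ be the differentials of the extremal map, normalized by \eqref{eq:norm}. The lift of this map has boundary values $h$, so $h_*\mu^*_\varphi=\mu^*_\psi$. Lemma~\ref{lem:lower}, Proposition~\ref{prop:schur} and Lemma~\ref{lem:upper} give
\[
K=\|\psi\|\lesssim E(\mu_\psi^*)\lesssim M(h)^2E(\mu^*_\varphi)\lesssim M(h)^2.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:car}}\label{sec:car}

\begin{proof}[Proof of Theorem~\ref{thm:car}]
Write the two points as $[\mathrm{id}],[h]\in\T(\Gamma)$. By Theorem~\ref{thm:equiv} and Lemma~\ref{lem:grunsky}, there is an absolute $C_0>0$ such that
\[
d=\tfrac12\log K_\Gamma(h)\le\log M(h)+C_0\le2c+C_0 .
\]
Together with $c\le d$, this is the first assertion. If $d\ge2C_0$, it gives $d\le4c$. If $d\le2C_0$, then $d\lesssim\tanh d\le3c$ by Lemma~\ref{lem:grunsky}.
\end{proof}

The failure of equality found by Markovic persists at large scales.

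\begin{proposition}\label{prop:gap}
For each $g\ge2$, there is a pseudo-Anosov mapping class $f$ such that, for $X\in\T_{g,0}$ on its axis,
\[
\frac12\le\lim_{k\to\infty}\frac{c(X,f^kX)}{d(X,f^kX)}<1 .
\]
\end{proposition}

\begin{proof}
For any pseudo-Anosov class, the numerator is subadditive in $k$ and the denominator is linear. So the limit exists and is the infimum of the ratios. It does not depend on $X$, and it is at least $\frac12$ by Theorem~\ref{thm:car}. If it equals $1$, then $c(X,f^kX)=d(X,f^kX)$ for all $k$, and the triangle inequality gives $c=d$ on the whole axis. Closed geodesics are dense in the unit cotangent bundle of moduli space~\cite{Mas81}, so every Teichm\"uller segment is a limit of segments of pseudo-Anosov axes. If all the limits were $1$, we would obtain $c=d$ on $\T_{g,0}$, contrary to~\cite{Mar18}.
\end{proof}

\section{Chains of dyadic intervals}\label{sec:chains}

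Dyadic intervals in $\R$ are taken half-open. A \emph{chain} is a finite sequence $P=(I_1,\dots,I_l)$ of dyadic intervals in which each $I_{k+1}$ is a half of $I_k$. We say that $I_k$ has \emph{position} $k$ in $P$. For a function $w\ge0$ on the dyadic intervals, put $w(P)=\sum_kw(I_k)$.

\begin{proposition}\label{prop:chains}
Let $N\ge1$, and let $\mathcal P$ be a countable family of chains, possibly with repetitions. Suppose that
\begin{enumerate}
\item every chain has at most $N$ members;
\item for all $I$ and $k\ge1$, at most $N/k$ chains contain $I$ in a position $\ge k$.
\end{enumerate}
Then, for every $w\ge0$,
\[
\sum_{P\in\mathcal P}w(P)^2\le1024\,N(1+\log N)\sum_Iw(I)^2 .
\]
\end{proposition}

\begin{proof}
Put $H=1+\log N\ge\sum_{k\le N}1/k$. Let $a_I(j)$ be the average of $w$ over the $j$ smallest dyadic intervals containing $I$, counting $I$ itself.

\smallskip
\underline{Discarding positions.}
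Fix a chain with $W=w(P)>0$, and write $w_k=w(I_k)$. Discard the position $k$ if at least one of the following holds:
\begin{enumerate}
\item[(a)] $w_1+\dots+w_k<W/2$;
\item[(b)] $w_k<W/(8Hk)$;
\item[(c)] $w_k<W/(128k)$, and $a_{I_k}(j)>W/(4k)$ for some $j\le k/2$.
\end{enumerate}
The positions in (a) have total weight less than $W/2$, and those in (b) at most $W/8$.

For (c), consider the block $2^i\le k<2^{i+1}$. The average in (c) involves only positions in $[2^{i-1},2^{i+1})$; let $S_i$ be their total weight. This average exceeds $W/2^{i+3}$. The weak-type inequality for the one-sided maximal function, which holds with constant one, shows that at most $2^{i+3}S_i/W$ positions of the block satisfy (c). Each has weight less than $W/2^{i+7}$. Since $\sum_iS_i\le2W$, the positions in (c) have total weight at most $W/8$.

The retained positions thus carry weight at least $W/4$. Summing over the chains gives
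\begin{equation}\label{eq:retained}
\sum_Pw(P)^2\le4\sum_Iw(I)\sum_{P\text{ retains }I}w(P).
\end{equation}

\smallskip
\underline{The chains that retain a given interval.}
Fix $I$, and let $k=k(P)$ be its position in a chain $P$ that retains it. First consider the chains with $w(P)\le128\,k\,w(I)$. By (1) and (2),
\[
\sum_Pk(P)=\sum_{j\le N}\#\{P:k(P)\ge j\}\le NH .
\]
These chains therefore contribute at most $128NH\,w(I)$ to the inner sum in \eqref{eq:retained}.

For each remaining chain, the first condition in (c) holds, so the second fails. Conditions (a) and (b) fail as well. As $k\,a_I(k)=w_1+\dots+w_k$, we obtain
\begin{equation}\label{eq:record}
w(P)\le2k\,a_I(k),\qquad a_I(k)\le8H\,w(I),\qquad
a_I(j)\le\tfrac12a_I(k)\quad(j\le k/2).
\end{equation}
Let $b_i$ be the largest value of $a_I(k(P))$ among the remaining chains with $2^i\le k(P)<2^{i+1}$, and put $b_i=0$ if there are none. If $i'\ge i+2$ and $b_{i'}>0$, then $b_i\le b_{i'}/2$ by \eqref{eq:record}. Summing separately over even and odd $i$, we get $\sum_ib_i\le32H\,w(I)$. By (2), at most $N/2^i$ chains belong to the $i$-th block, and each has $w(P)\le2^{i+2}b_i$. So the remaining chains also contribute at most $128NH\,w(I)$. Substitution in \eqref{eq:retained} proves the proposition.
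\end{proof}

\section{Extension without a group and Theorem~\ref{thm:univ}}\label{sec:univ}

Both $M$ and $K$ are submultiplicative, and $M\le K$. Hence both are continuous on $\T$, and it suffices to prove the inequality of Theorem~\ref{thm:univ} at Strebel points. In this section, $h$ is therefore the boundary map of a Teichm\"uller map of dilatation $K=K(h)$, with differentials $\varphi,\psi$ on $\Hh$ satisfying \eqref{eq:norm}. We normalize $h(\infty)=\infty$ and put $M=M(h)$.

\subsection{Dyadic weights}
For a dyadic interval $I$, define
\[
w_\varphi(I)^2=\int_{\dist(x,I)<5|I|}\int_0^{2|I|}
|\varphi(x+iy)|\Bigl(\frac y{|I|}\Bigr)^{1/2}dy\,dx ,
\]
and define $w_\psi$ in the same way. The next lemma applies to both.

\begin{lemma}\label{lem:weights}
We have $\sum_Iw_\varphi(I)^2\lesssim\|\varphi\|$. Moreover:
\begin{enumerate}
\item $|I|\,|\varphi(x+iy)|^{1/2}\lesssim w_\varphi(I)$ if $\dist(x,I)\le4|I|$ and $|I|/2\le y\le|I|$;
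\item every open interval of length $|I|$ whose closure meets $\overline I$ contains a point $x$ such that the segment from $x$ to $x+i|I|$ has $\varphi$-length $\lesssim w_\varphi(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $x+iy$ lies in the regions of boundedly many intervals of each length $|I|\ge y/2$, and the factors $(y/|I|)^{1/2}$ form a geometric series. This gives the first assertion. Statement (1) is the mean value inequality on a disk of radius $|I|/4$. For (2), average the length over $x$ and apply the Cauchy--Schwarz inequality, using $\int_0^{|I|}(y/|I|)^{-1/2}dy=2|I|$.
\end{proof}

For a dyadic interval $J$ in the target, let $J^-$ and $J^+$ be its left and right neighbors of the same length. Let $m(J)$ be the $\mu_\psi$-measure of the trajectories with one endpoint in $J$ and the other outside the closure of $J^-\cup J\cup J^+$.

\begin{lemma}\label{lem:target}
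$K\lesssim\sum_Jm(J)^2$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a trajectory of $\psi$ with real endpoints $a<b$, and let $r$ be the power of $2$ with $2r<b-a\le4r$. By (U3), $\alpha$ is no longer than the polygonal path $a$, $a+ir$, $b+ir$, $b$. Lemma~\ref{lem:weights}(1) gives
\[
\len_\psi(\alpha)\lesssim\sum_Jw_\psi(J),
\]
where $J$ runs over the dyadic intervals of length at most $r$ that contain $a$ or $b$. For each such $J$, the trajectory $\alpha$ is counted in $m(J)$. By (U1),
\[
K\lesssim\sum_Jm(J)w_\psi(J)\lesssim K^{1/2}\Bigl(\sum_Jm(J)^2\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Two chains for each target interval}
Given $J$, put $A=h^{-1}(\overline J)=[a^-,a^+]$ and $A^\pm=h^{-1}(J^\pm)$. Let $r$ and $r_\pm$ be the largest powers of $2$ with
\[
r\le|A|,\qquad r_\pm\le\min\{|A^\pm|,|A|\}.
\]
Let $P^\pm(J)$ be the chain of all dyadic intervals $I$ with $a^\pm\in I$ and $r_\pm\le|I|\le r$.

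\begin{lemma}\label{lem:source}
$m(J)\lesssim w_\varphi(P^-(J))+w_\varphi(P^+(J))$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:weights}(2) to the last member of $P^\pm(J)$ and to the open subinterval of $A^\pm$ of length $r_\pm$ adjacent to $A$. This gives points $x^\pm$. Let $\sigma$ be the polygonal path $x^-$, $x^-+ir$, $x^++ir$, $x^+$. Its parts below the heights $r_\pm$ are controlled by the choice of $x^\pm$. Its horizontal part has Euclidean length less than $4r$. Lemma~\ref{lem:weights}(1) applies to this part and to each dyadic piece of the remaining vertical parts. Hence
\[
\len_\varphi(\sigma)\lesssim w_\varphi(P^-(J))+w_\varphi(P^+(J)).
\]
A trajectory counted in $m(J)$ is the image of a trajectory of $\varphi$ with one endpoint in $(x^-,x^+)$ and the other outside $[x^-,x^+]$. The latter trajectory meets $\sigma$, so (U2) completes the proof.
\end{proof}

\begin{lemma}\label{lem:packing}
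Each of the families $\{P^-(J)\}_J$ and $\{P^+(J)\}_J$ satisfies the hypotheses of Proposition~\ref{prop:chains} with $N\lesssim M$.
\end{lemma}

\begin{proof}
We treat $P^-$; the other case is symmetric. Since $|J^-|=|J|$, \eqref{eq:square} gives $\log(|A|/|A^-|)\lesssim M$. So each chain has $\lesssim M$ members.

Fix a dyadic interval $I$ with closure $[s,s+l]$. If $I$ has position at least $k$ in $P^-(J)$, then
\begin{equation}\label{eq:position}
a^-\in[s,s+l],\qquad|A|\ge2^{k-1}l,\qquad\min\{|A^-|,|A|\}<2l .
\end{equation}
We must show that there are $\lesssim M/k$ such $J$.

Suppose first that $k\ge3$, so that $|A^-|<2l$. Put $x_0=s-2l$, $x_1=s+l$, $x_2=s+2^{k-1}l$, and $Q=(x_0,x_1,x_2,\infty)$. Then $A^-\subset[x_0,x_1]$ and $A\supset[x_1,x_2]$. Therefore
\[
\overline J\supset[h(x_1),h(x_2)],\qquad|J|=|J^-|\le h(x_1)-h(x_0).
\]
At most one dyadic interval of each length satisfies the first condition. So, if any such $J$ exists, then $t'=t(hQ)\le1$ and the number of such $J$ is at most $1+\log_2(1/t')$. Since $t(Q)=(2^{k-1}-1)/3\ge1$, \eqref{eq:mod} gives
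\[
1+\log_2(1/t')\asymp\frac1{\Lambda(hQ)}\le\frac M{\Lambda(Q)}\asymp\frac Mk .
\]

Now let $k\le2$. Divide $[s-2l,s+3l]$ into ten equal intervals. By \eqref{eq:position}, $A$ contains one of them. One of $A$ and $A^-$ is contained in their union, so $|J|\le|h([s-2l,s+3l])|$. By \eqref{eq:square}, the images of the ten intervals have lengths within a factor $e^{O(M)}$ of each other. This leaves $\lesssim M$ choices for $J$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:univ}]
The four lemmas and Proposition~\ref{prop:chains} give
\[
K\lesssim\sum_Jm(J)^2\lesssim\sum_{J,\pm}w_\varphi(P^\pm(J))^2
\lesssim M\log(2M)\sum_Iw_\varphi(I)^2\lesssim M\log(2M).\qedhere
\]
\end{proof}

\section{Pseudo-Anosov maps and sharpness}\label{sec:sharp}

Let $X=\Hh/\Gamma$ be a closed surface on the axis of a pseudo-Anosov mapping class with stretch factor $\lambda>1$. The class is represented by a self-map of $X$ that has the form $x+iy\mapsto\lambda^{-1}x+i\lambda y$ in natural coordinates of a differential $q$. Let $F:\Hh\to\Hh$ be a lift, and let $h_n$ be the boundary map of $F^n$. In this section, implied constants may depend on $X$, $q$ and $\lambda$, but not on $n$.

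\begin{proposition}\label{prop:sharp}
For $n\ge1$,
\[
M(h_n)\asymp\lambda^n,\qquad K(h_n)\asymp n\lambda^n,\qquad K_\Gamma(h_n)=\lambda^{2n}.
\]
\end{proposition}

The \emph{flat metric} $|q|^{1/2}$ on $\Hh$ is complete and CAT(0). Since $X$ is compact, it is quasi-isometric to the hyperbolic metric. Hence any two boundary points are joined by a flat geodesic, and every such geodesic lies at uniformly bounded Hausdorff distance from the hyperbolic geodesic with the same endpoints~\cite{BH99}. The map $F^n$ is $\lambda^{|n|}$-bi-Lipschitz in the flat metric. Being affine, it sends flat geodesics to flat geodesics.

\subsection{Quadrilaterals}

\begin{lemma}\label{lem:Mupper}
$M(h_n)\lesssim\lambda^n$ for $n\ge1$.
\end{lemma}

\begin{proof}
Put $L(Q)=1+|\log t(Q)|$. The two pairs of opposite edges of the ideal polygon spanned by $Q$ are at hyperbolic distances $\operatorname{arcosh}(1+2t(Q)^{\pm1})$. So $L(Q)$ is comparable to one plus the larger of these distances. By the preceding paragraph, this remains true when flat geodesics and flat distances are used. Consequently,
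\begin{equation}\label{eq:L}
L(h_jQ)\lesssim\lambda^{|j|}L(Q)\qquad(j\in\mathbb Z),
\end{equation}
with a constant independent of $j$ and $Q$.

If $\Lambda(Q)$ and $\Lambda(h_nQ)$ lie on the same side of $1$, their ratio is $\lesssim\lambda^n$ by \eqref{eq:mod} and \eqref{eq:L}. Otherwise, since $F$ is $\lambda^2$-quasiconformal, there is $j\in[0,n]$ with $\lambda^{-2}\le\Lambda(h_jQ)\le\lambda^2$. Then $L(h_jQ)\lesssim1$, and
\[
\Lambda(h_nQ)/\Lambda(Q)\lesssim L(h_nQ)L(Q)\lesssim\lambda^{n-j}\lambda^j=\lambda^n.\qedhere
\]
\end{proof}

\subsection{A test function}

\begin{lemma}\label{lem:Klower}
$K(h_n)\gtrsim n\lambda^n$ for $n\ge1$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Fix a compact vertical segment $\tau\subset\Hh$ that contains no zero of $q$ and projects injectively to $X$. All but countably many of its points lie on horizontal trajectories that avoid the zeros, and these trajectories are flat geodesics. For a constant $R$ fixed below, choose such points $y_0<\dots<y_N$ in $\tau$ with gaps at least $R\lambda^{-n}$ and with $N\asymp\lambda^n$. Let $\alpha_j$ be the trajectory through $y_j$. Its endpoints divide $\partial\Hh$ into closed arcs $A_j^-$ and $A_j^+$, labeled so that $A_j^-$ increases with $j$.

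\smallskip
\underline{A function of small energy in the target.}
The segment $F^n\tau$ is a common perpendicular of the geodesics $F^n\alpha_j$, so consecutive ones are at flat distance at least $R$. Fix $R$ so large that the hyperbolic geodesics $\beta_j=(F^n\alpha_j)^*$ are at distance at least $1$ from each other. A M\"obius map takes $\beta_{j-1}$ and $\beta_j$ to $|z|=1$ and $|z|=e^D$, with $D\ge1$. In this coordinate, let $U_j$ be $(\log|z|)/D$, truncated to $[0,1]$. It has Dirichlet integral $\pi/D\le\pi$. The gradients of the $U_j$ are supported in essentially disjoint regions, so $U=U_1+\dots+U_N$ has Dirichlet integral at most $\pi N$.

The continuous function $u=U\circ h_n$ on $\partial\Hh$ therefore has an extension with Dirichlet integral at most $\pi NK(h_n)$. By Dirichlet's principle and Douglas' formula,
\[
\iint_{\R^2}\frac{(u(a)-u(b))^2}{(a-b)^2}\,da\,db\lesssim NK(h_n).
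\]
We have $u\le j$ on $A_j^-$ and $u\ge k$ on $A_k^+$. Hence a pair $(a,b)$ belongs to $A_j^-\times A_k^+$ for at most $(u(a)-u(b))^2$ pairs of indices $j<k$. It follows that
\begin{equation}\label{eq:douglas}
\sum_{j<k}L_{jk}\lesssim NK(h_n),\qquad
L_{jk}:=\iint_{A_j^-\times A_k^+}\frac{da\,db}{(a-b)^2}=2\log\coth\frac{D_{jk}}2,
\end{equation}
where $D_{jk}=d_\Hh(\alpha_j^*,\alpha_k^*)$.

\smallskip
\underline{Long rectangles in the source.}
Fix one side of $\tau$. For $l\ge1$, call a point of $\tau$ \emph{$l$-singular} if the horizontal ray leaving it on that side reaches a zero within flat length $l$. There are finitely many separatrices on $X$, and the horizontal return time to the image of $\tau$ is bounded below. So there are at most $C_1l$ such points, for some constant $C_1$.

If $[y_j,y_k]$ contains no $l$-singular point, it is a side of a flat rectangle of length $l$. Then $\alpha_j^*$ and $\alpha_k^*$ stay within bounded distance of each other along a length $\gtrsim l$, provided that $l$ exceeds a constant $l_0\ge1$. Disjoint hyperbolic geodesics diverge exponentially from their common perpendicular. After increasing $l_0$, we thus have $\log(1/D_{jk})\gtrsim l$, and so $L_{jk}\gtrsim l$.

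Let $1\le p\le\min\{N/2,N/(8C_1l_0)\}$, and take $l=N/(8C_1p)$. There are at least $N/2$ intervals $[y_j,y_{j+p}]$, and each point lies in at most $2p$ of them. At most $2pC_1l=N/4$ of them contain an $l$-singular point. Therefore
\[
\sum_jL_{j,j+p}\gtrsim N^2/p .
\]
Summing over $p$ and using \eqref{eq:douglas}, we obtain $K(h_n)\gtrsim N\log N\asymp n\lambda^n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
The last equality is Teichm\"uller's theorem. The two lemmas and the inequality of Theorem~\ref{thm:univ} give
\[
n\lambda^n\lesssim K(h_n)\lesssim M(h_n)\log(2M(h_n))\lesssim nM(h_n)\lesssim n\lambda^n .
\]
So all these quantities are comparable.
\end{proof}

Thus $K_\Gamma(h_n)\asymp M(h_n)^2$ and $K(h_n)\asymp M(h_n)\log(2M(h_n))$, while $M(h_n)$ grows geometrically. This completes the proofs of Theorems~\ref{thm:equiv} and~\ref{thm:univ}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
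For (1), Theorem~\ref{thm:univ} and $M(h)\le K(h)=e^{2d}$ give $M(h)\gtrsim e^{2d}/(1+d)$. Now apply Lemma~\ref{lem:grunsky}.

For (2), change the base point and use $K(h)\le K_\Gamma(h)\lesssim M(h)^2\le K(h)^2$. If $\Gamma$ is cocompact, $\T(\Gamma)$ contains a pseudo-Anosov axis. By Proposition~\ref{prop:sharp}, this axis contains pairs of points with
\[
d_{\T(\Gamma)}=n\log\lambda,\qquad d_\T=\tfrac12n\log\lambda+\tfrac12\log n+O(1).
\]
Hence the factor $2$ cannot be decreased.
\end{proof}

\begin{thebibliography}{EKMR15}

\bibitem[Ahl66]{Ahl66} L. V. Ahlfors, \emph{Lectures on quasiconformal mappings}, Van Nostrand, 1966.

\bibitem[AH95]{AH95} J. M. Anderson and A. Hinkkanen, \emph{Quadrilaterals and extremal quasiconformal extensions}, Comment. Math. Helv. \textbf{70} (1995), 455--474.

\bibitem[BA56]{BA56} A. Beurling and L. Ahlfors, \emph{The boundary correspondence under quasiconformal mappings}, Acta Math. \textbf{96} (1956), 125--142.

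\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CR07]{CR07} Y.-E. Choi and K. Rafi, \emph{Comparison between Teichm\"uller and Lipschitz metrics}, J. Lond. Math. Soc. (2) \textbf{76} (2007), 739--756.

\bibitem[Ear74]{Ear74} C. J. Earle, \emph{On the Carath\'eodory metric in Teichm\"uller spaces}, Ann. of Math. Stud. \textbf{79} (1974), 99--103.

\bibitem[EKMR15]{EKMR15} O. El-Fallah, K. Kellay, J. Mashreghi and T. Ransford, \emph{One-box conditions for Carleson measures for the Dirichlet space}, Proc. Amer. Math. Soc. \textbf{143} (2015), 679--684.

\bibitem[GL00]{GL00} F. P. Gardiner and N. Lakic, \emph{Quasiconformal Teichm\"uller theory}, Amer. Math. Soc., 2000.

\bibitem[GM91]{GM91} F. P. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991), 209--237.

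\bibitem[GM20]{GM20} D. Gekhtman and V. Markovic, \emph{Classifying complex geodesics for the Carath\'eodory metric on low-dimensional Teichm\"uller spaces}, J. Anal. Math. \textbf{140} (2020), 669--694.

\bibitem[Kra81]{Kra81} I. Kra, \emph{The Carath\'eodory metric on abelian Teichm\"uller disks}, J. Analyse Math. \textbf{40} (1981), 129--143.

\bibitem[Kru04]{Kru04} S. L. Krushkal, \emph{Complex geometry of the universal Teichm\"uller space}, Siberian Math. J. \textbf{45} (2004), 646--668.

\bibitem[K\"uh82]{Kuh82} R. K\"uhnau, \emph{Quasikonforme Fortsetzbarkeit, Fredholmsche Eigenwerte und Grunskysche Koeffizientenbedingungen}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{7} (1982), 383--391.

\bibitem[Lak97]{Lak97} N. Lakic, \emph{Strebel points}, Contemp. Math. \textbf{211} (1997), 417--431.

\bibitem[Leh83]{Leh83} M. Lehtinen, \emph{The dilatation of Beurling--Ahlfors extensions of quasisymmetric functions}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{8} (1983), 187--191.

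\bibitem[Leh87]{Leh87} O. Lehto, \emph{Univalent functions and Teichm\"uller spaces}, Springer, 1987.

\bibitem[Lev83]{Lev83} G. Levitt, \emph{Foliations and laminations on hyperbolic surfaces}, Topology \textbf{22} (1983), 119--135.

\bibitem[LSY04]{LSY04} K. Liu, X. Sun and S.-T. Yau, \emph{Canonical metrics on the moduli space of Riemann surfaces. I}, J. Differential Geom. \textbf{68} (2004), 571--637.

\bibitem[Mar18]{Mar18} V. Markovic, \emph{Carath\'eodory's metrics on Teichm\"uller spaces and L-shaped pillowcases}, Duke Math. J. \textbf{167} (2018), 497--535.

\bibitem[Mas81]{Mas81} H. Masur, \emph{Dense geodesics in moduli space}, Ann. of Math. Stud. \textbf{97} (1981), 417--438.

\bibitem[McM89]{McM89} C. McMullen, \emph{Amenability, Poincar\'e series and quasiconformal maps}, Invent. Math. \textbf{97} (1989), 95--127.

\bibitem[Min96]{Min96} Y. N. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. \textbf{83} (1996), 249--286.

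\bibitem[Roy71]{Roy71} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, Ann. of Math. Stud. \textbf{66} (1971), 369--383.

\bibitem[\v Sar24]{Sar24} D. \v Sari\'c, \emph{Quadratic differentials and foliations on infinite Riemann surfaces}, Duke Math. J. \textbf{173} (2024).

\bibitem[Sch81]{Sch81} M. Schiffer, \emph{Fredholm eigenvalues and Grunsky matrices}, Ann. Polon. Math. \textbf{39} (1981), 149--164.

\bibitem[Str84]{Str84} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem[Str99]{Str99} K. Strebel, \emph{On the dilatation of extremal quasiconformal mappings of polygons}, Comment. Math. Helv. \textbf{74} (1999), 143--149.

\bibitem[Wu97]{Wu97} S. Wu, \emph{Moduli of quadrilaterals and extremal quasiconformal extensions of quasisymmetric functions}, Comment. Math. Helv. \textbf{72} (1997), 593--604.

\bibitem[Yeu05]{Yeu05} S.-K. Yeung, \emph{Quasi-isometry of metrics on Teichm\"uller spaces}, Int. Math. Res. Not. (2005), no.~4, 239--255.

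\end{thebibliography}
\end{document}
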